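\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage{enumerate,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\newtheorem{question}{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\renewcommand{\SS}{\mathcal{S}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

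\title[Frequent hypercyclicity and the invariant subset problem]{Frequently hypercyclic operators on $L^p$ without non-trivial closed invariant subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1<p<2$, we construct an invertible operator $T$ on $L^p[0,1]$ which admits an ergodic probability measure with full support and such that every non-zero vector is hypercyclic for $T$ and for $T^{-1}$. A frequently hypercyclic operator on a uniformly convex space may thus have no non-trivial closed invariant subset. Every non-zero vector is reiteratively hypercyclic for $T$, hence $\mathcal U$-frequently hypercyclic with respect to some weighted upper density. Such operators also exist on spaces having cotype $2$ and type $r$ for all $r<2$.
\end{abstract}

\maketitle

Let $T$ be a bounded operator on a separable Banach space $X$. For $x\in X$ and $V\subseteq X$, put $N(x,V)=\{n\in\N: T^nx\in V\}$. The vector $x$ is hypercyclic when $N(x,V)\neq\emptyset$ for each non-empty open set $V$, and we write $HC(T)$ for the set of such vectors. Asking all these sets to have positive lower density, positive upper density, or positive upper Banach density
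\[\overline{Bd}(A)=\lim_{L\to\infty}\ \limsup_{k\to\infty}\frac{\#(A\cap[k+1,k+L])}{L}\]
leads respectively to frequently hypercyclic vectors \cite{BG}, $\mathcal U$-frequently hypercyclic vectors \cite{Sh}, and reiteratively hypercyclic vectors \cite{BMPP}. The last ones form the set $RHC(T)$. An operator is given one of these names when it has a corresponding vector. It is called ergodic when it admits an ergodic invariant Borel probability measure with full support. By Birkhoff's theorem, it is then frequently hypercyclic.

Ernst, Esser and Menet \cite{EEM} filled the gap between the two upper densities. Let $\SS$ be the class of non-decreasing positive sequences $a$ which tend to infinity and for which $a_n/(a_0+\dots+a_{n-1})$ decreases to $0$. Let $UFHC_a(T)$ be the set of vectors $x$ such that
\[\limsup_{L\to\infty}\frac{\sum_{n\le L,\ T^nx\in V}a_n}{\sum_{n\le L}a_n}>0\]
for each non-empty open set $V$. They proved that
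\begin{equation}\label{eq:EEM}
RHC(T)=\bigcup_{a\in\SS}UFHC_a(T).
\end{equation}
By a theorem of B\`es, Menet, Peris and Puig \cite{BMPP}, this set is either empty or equal to $HC(T)$. One would like to know how large it can be.

This leads to the invariant subset problem, since $T$ has no non-trivial closed invariant subset exactly when $HC(T)=X\setminus\{0\}$. Read \cite{Read} found such an operator on $\ell^1$, and Grivaux and Roginskaya \cite{GR} treated a large class of non-reflexive spaces. Reflexive spaces have been reached only very recently. The coupled-block construction \cite{CB} (see \cite{Mot} for an exposition) gives a Hilbert space operator without non-trivial closed invariant subspaces, and there are counterparts on $L^p$ \cite{Lp}. Badea, Calderaro, Noor and Reis \cite{BCNR} obtained a Hilbert space operator without non-trivial closed invariant subsets, and Walmsley \cite{Wal} an invertible one.

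\begin{question}\label{Q1}
Is there an operator on a reflexive Banach space for which every non-zero vector is reiteratively hypercyclic? Can a frequently hypercyclic operator on such a space have no non-trivial closed invariant subset?
\end{question}

On a reflexive space, a reiteratively hypercyclic operator has an invariant probability measure with full support, by a result of Grivaux and L\'opez-Mart\'inez \cite{GLM} which extends earlier work of Grivaux and Matheron \cite{GM}. Both questions therefore ask whether an operator can have a non-trivial invariant probability measure and no non-trivial closed invariant set. The method of \cite{BCNR,Wal} rules this out. There, cyclic vectors are made hypercyclic by arranging that a dense set of polynomials in $T$ are strong limits of powers of $T$. But a strong limit of powers preserves every invariant measure, so that $\delta_0$ is the only one. We know of no earlier example answering Question~\ref{Q1}, and our purpose is to provide one.

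\begin{theorem*}
Let $1<p<2$. There exists an invertible operator $T$ on $L^p[0,1]$ such that:
\begin{enumerate}
\item $T$ is ergodic, and in particular frequently hypercyclic;
\item every non-zero vector is hypercyclic for $T$ and for $T^{-1}$.
\end{enumerate}
Moreover,
\[RHC(T)=\bigcup_{a\in\SS}UFHC_a(T)=L^p[0,1]\setminus\{0\}.\]
\end{theorem*}

The operator is a norm limit built from matrices of finite order, each of which carries an invariant measure. In Section~\ref{s1}, we show how to enlarge such a matrix so that prescribed commuting operators become polynomials in the new matrix, while the measure hardly moves.

Section~\ref{s2} contains the two main steps, which we call separation and conversion as in \cite{BCNR}. The first makes every non-zero vector cyclic. The second provides, for a polynomial $q$ and a vector $x$, a power $T^c$ with $T^cx$ close to $q(T)x$. The exponent has to depend on $x$, for the reason given above. We find it with the help of Weil's estimate for character sums, and this is the only place where $p<2$ matters.

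In Section~\ref{s3}, we pass to the limit. One idea used there is borrowed from \cite{CB,BCNR}: the space is repeatedly embedded diagonally in two copies of itself, polynomials act independently on the two copies, and one averages over all sequences of signs. The nilpotent matrices of those papers have no non-trivial invariant measure, so our finite-dimensional steps are different, and we use none of their results. The case of Hilbert spaces is not settled here.

\section{Operators of finite order and their extensions}\label{s1}

\begin{notation}
Scalars are complex, $\T$ is the unit circle, and $\ee(\theta)=\exp(2\pi\mathrm{i}\theta)$. We fix $1\le p<2$, with conjugate exponent $p'$, and a Banach sequence space $E$ whose unit vectors form a normalized $1$-unconditional basis. We assume that there is an infinite set $\Lambda\subseteq\N$ such that the norm of $E$ is the $\ell^p$-norm on sequences supported in $\Lambda$. The operator will act on $E(\ell^2)$, the space of sequences $(x_j)$ in $\ell^2$ with $(\|x_j\|)\in E$.
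\end{notation}

A \emph{finite sum} is a space $F=(\bigoplus_{j\in J}H_j)_E$, where $J\subset\N$ is finite and the \emph{blocks} $H_j$ are non-zero finite-dimensional Hilbert spaces. Given a Hilbert space $K$, we set
\[F(K)=F\otimes K=\Big(\bigoplus_{j\in J}H_j\otimes K\Big)_E,\]
so that $\|u\otimes k\|=\|u\|\|k\|$. If $(u_i)$ is a basis of $F$ and $x=\sum u_i\otimes x_i\in F(K)$, then $\sum\|x_i\|\le C\|x\|$ with $C$ independent of $K$. An operator $A$ on $F$ acts on $F(K)$ as $A\otimes I$, which we still denote by $A$. The supremum over $K$ of the norms of these operators is finite, and is denoted by $\|A\|_*$.

An operator is \emph{blockwise} if it leaves every block invariant. By unconditionality, its norm is the supremum of its norms on the blocks. Unless otherwise stated, new blocks are always placed at unused indices of $\Lambda$.

\begin{definition}
A \emph{stage} is a triple $(F,T,\mu)$, where $F$ is a finite sum, $T$ is an operator of finite order on $F$, and $\mu$ is a finitely supported $T$-invariant probability measure on $F$.

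A stage $(F',T',\mu')$ is an \emph{$\eta$-extension} of $(F,T,\mu)$ if $F'=F\oplus R$ is obtained by adding blocks to $F$, and if there is an invertible blockwise operator $D$ on $R$ such that
\[\|D^{\pm1}\|\le1+\eta,\qquad \|T'-T\oplus D\|_*\le\eta,\qquad d(\mu,\mu')\le\eta.\]
Here $d$ is the Prokhorov distance. We write $P$ for the canonical projection of $F'$ onto $F$, or of $F'(K)$ onto $F(K)$.
\end{definition}

Both $P$ and $I-P$ are contractions. An $\eta'$-extension of an $\eta$-extension is an $(\eta+\eta')$-extension. Recall also that $d(\mu,\mu')\le\eta$ as soon as $\mu$ and $\mu'$ are the laws of two random vectors which are within $\eta$ of each other with probability at least $1-\eta$.

We call a function $f$ \emph{admissible} if it is either a monomial $z^c$ with $c\in\Z$, or a polynomial with $\max_{\T}|f|<2$.

\begin{lemma}\label{stab}
Let $(F,T,\mu)$ be a stage, $\LL$ a finite set of admissible functions and $\eps>0$. If $\eta$ is small enough, every $\eta$-extension satisfies
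\[\sum_{f\in\LL}\|f(T')-f(T)\oplus f(D)\|_*\le\eps\qquad\text{and}\qquad\max_{f\in\LL}\|f(D)\|\le2.\]
\end{lemma}

\begin{proof}
For $\eta\le1$, the bound $\|(T\oplus D)^{\pm1}\|_*\le\|T^{\pm1}\|_*+2$ does not depend on the extension. The first estimate follows by continuity of products and inverses. The second is clear for monomials. For polynomials, von Neumann's inequality on each block gives $\|f(D)\|\le\max_{|z|\le1+\eta}|f(z)|$.
\end{proof}

The next lemma separates the eigenvalues of $T$. Merely perturbing them would destroy the measure, so each eigenvalue is replaced by a cluster, along which most of a long orbit stays close to the old one.

\begin{lemma}\label{ref}
Let $(F,T,\mu)$ be a stage and $(u_i)_{1\le i\le d}$ a basis of eigenvectors of $T$. Let $U$ be an operator of finite order which is diagonal in this basis and preserves $\mu$. For every $\eta>0$, there is an $\eta$-extension $(F',T',\mu')$ with the following properties.
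\begin{enumerate}[(i)]
\item $T'$ has simple eigenvalues and a basis of eigenvectors $(u_{i,k})_{i\le d,\,0\le k\le m_i}$ such that $u_{i,0}=u_i$ and $Pu_{i,k}=u_i$.
\item If $Gu_i=g_iu_i$ for all $i$, the operator $G'$ defined by $G'u_{i,k}=g_iu_{i,k}$ is of the form $G\oplus G^\sharp$, with $G^\sharp$ blockwise and $\|G^\sharp\|\le\max|g_i|$. If $\max|g_i|<2$, then $G'=f(T')$ for some admissible polynomial $f$.
\item The operator $U'$ associated with $U$ by \textup{(ii)} is a power of $T'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\eta<1$. Write $Tu_i=\lambda_iu_i$. Choose $\kappa>0$ such that $\kappa\sum|x_i|\|u_i\|\le\eta/2$ for every $x=\sum x_iu_i$ in the support of $\mu$. For $i=1,\dots,d$ in turn, we choose a rational number $\theta_i$ with $Uu_i=\ee(\theta_i)u_i$, and then a sum
\[\varphi_i(s)=\sum_{k=0}^{m_i}a_{i,k}\,\ee\big((\theta_i+k)s\big)\quad\text{with}\quad|\varphi_i(s)-1|\le\kappa\ \text{ for }0\le s\le1-\eta.\]
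Such a sum exists by Runge's theorem, applied to a branch of $z^{-\theta_i}$ on the arc $\ee([0,1-\eta])$. Taking $\theta_{i+1}>\theta_i+m_i$, we make all the numbers $\theta_i+k$ distinct.

For each $i$ and $1\le k\le m_i$, add a one-dimensional block with unit vector $r_{i,k}$. Put $r_{i,0}=0$ and $u_{i,k}=u_i+\delta r_{i,k}$, where $\delta>0$ is so small that $\delta\sum_{i,k}|x_ia_{i,k}|\le\eta/2$ on the support of $\mu$. The $u_{i,k}$ form a basis of the new space $F'$, and the first part of (ii) holds with $G^\sharp r_{i,k}=g_ir_{i,k}$. Given a multiple $N$ of the order of $T$, define
\[T'u_{i,k}=\lambda_i\,\ee\Big(\frac{\theta_i+k}{N}\Big)u_{i,k}.\]
Then $T'$ has finite order and $T'^N=U'$. As $N\to\infty$, the operator $T'$ tends to $T\oplus T^\sharp$ on the fixed space $F'$. We fix $N$ so large that $\|T'-T\oplus T^\sharp\|_*\le\eta$ and that the eigenvalues of $T'$ are distinct.

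Let $\Sigma\subset\T$ be the set of these eigenvalues and $(L_\sigma)_{\sigma\in\Sigma}$ the corresponding Lagrange polynomials. The polynomial
\[\sum_{\sigma\in\Sigma}g_\sigma L_\sigma(z)\Big(\frac{1+\bar\sigma z}{2}\Big)^n\]
takes the value $g_\sigma$ at $\sigma$, and its maximum modulus on $\T$ tends to $\max|g_\sigma|$ as $n\to\infty$. This completes the proof of (ii).

It remains to define $\mu'$. Let $W:F\to F'$ be given by $Wu_i=\sum_ka_{i,k}u_{i,k}$. Let $x$ have law $\mu$, let $t$ be independent of $x$ and uniform on $\{0,\dots,N-1\}$, and let $\mu'$ be the law of $T'^tWx$. Since $T'^NW=WU$ and $U$ preserves $\mu$, the measure $\mu'$ is $T'$-invariant. Moreover
\[T'^tWx=\sum_ix_i\lambda_i^t\varphi_i(t/N)\,u_i+\delta\sum_{i,k}x_i\lambda_i^t\,a_{i,k}\,\ee\big((\theta_i+k)t/N\big)\,r_{i,k}.\]
Hence $\|T'^tWx-T^tx\|\le\eta$ when $t/N\le1-\eta$, which happens with probability at least $1-\eta$. As $T^tx$ has law $\mu$, we get $d(\mu,\mu')\le\eta$.
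\end{proof}

We refer to this extension as a \emph{refinement} along $(u_i)$. When $U$ is not mentioned, it is the identity.

Give $\{-1,1\}$ its uniform probability, and let $\one_-,\one_+$ be the indicator functions of its two points. The \emph{double} of a stage $(F,T,\mu)$ is the stage $(F(L^2(\{-1,1\})),T,\mu)$, in which $F$ is identified with the constant functions. It occupies the same indices as $F$.

\begin{definition}\label{split}
An \emph{$\eta$-splitting} of $(F,T,\mu)$ is an $\eta$-extension $(F',T',\mu')$ of its double, obtained by refinement along $(u_i\otimes\one_\pm)$, where $(u_i)$ is a basis of eigenvectors of $T$.
\end{definition}

A splitting has two properties that we shall need. First, by Lemma~\ref{ref}(ii), for all admissible $f_-,f_+$ we can fix an admissible polynomial $[f_-,f_+]$ such that
\begin{equation}\label{eq:bracket}
[f_-,f_+](T')=\big(f_-(T)\otimes\one_-+f_+(T)\otimes\one_+\big)\oplus B,
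\end{equation}
with $B$ blockwise and $\|B\|\le2$. Secondly, the eigenvectors of $T'$ lying above the vectors $u_i\otimes\one_+$ span a $T'$-invariant subspace $M$ satisfying
\begin{equation}\label{eq:M}
F\otimes\one_+\subseteq M\qquad\text{and}\qquad P(M)=F\otimes\one_+.
\end{equation}

\section{Separation and conversion}\label{s2}

Let $\Omega$ be a probability space and $F$ a finite sum. We view $x\in F(L^2(\Omega))$ as a function $\omega\mapsto x(\omega)\in F$. A continuous functional $y$ on this space is given by a function $\omega\mapsto y_\omega\in F^*$, through $y(x)=\int y_\omega(x(\omega))\,d\omega$. If $\|x\|,\|y\|\le1$, then for each block $H$ of $F$,
\begin{equation}\label{eq:blocks}
\int\|x_H(\omega)\|^2\,d\omega\le1\qquad\text{and}\qquad\int\|y_\omega|_H\|^2\,d\omega\le1,
\end{equation}
where $x_H$ is the component of $x$ in $H$. If $\gamma$ is a measurable map from $\Omega$ to a finite set of polynomials, we put
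\[\gamma(T)=\sum_ff(T)\otimes\one_{\{\gamma=f\}}.\]

The following proposition says that, in a suitable extension, a vector lying outside an invariant subspace $M$ can be sent into a direction detected by any functional which does not vanish on $M$.

\begin{proposition}[Separation]\label{sep}
Let $(F,T,\mu)$ be a stage, $M$ a non-trivial $T$-invariant subspace of $F$, and $\alpha,\eta>0$. There are an $\eta$-extension $(F',T',\mu')$ and a finite set $\GG$ of admissible polynomials with the following property. Let $x\in F'(L^2(\Omega))$ and $y\in F'(L^2(\Omega))^*$ have norm at most $1$, and assume that
\begin{equation}\label{eq:event}
\dist(Px(\omega),M)\ge\alpha\qquad\text{and}\qquad\|y_\omega|_M\|\ge\alpha
\end{equation}
with probability at least $1/2$. Then $|y(\gamma(T')x)|\ge1$ for some measurable $\gamma:\Omega\to\GG$.
\end{proposition}

\begin{proof}
Since $T$ is diagonalizable, $F$ has a normalized basis $(u_i)_{i\in A\cup B}$ with $Tu_i=\lambda_iu_i$, where $A$ and $B$ are disjoint and $(u_b)_{b\in B}$ spans $M$. Let $d=\dim F$. There is $\beta>0$ such that \eqref{eq:event} forces $Px(\omega)$ to have a coordinate of modulus at least $\beta$ on some $u_i$ with $i\in A$, and $|y_\omega(u_b)|\ge\beta$ for some $b\in B$.

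Put $\rho=1+\eta/4$ and $\eps=\eta/(4d)$. Consider the functions
\begin{equation}\label{eq:psi}
\psi(z)=s+(z-\zeta)\sum_{n\in\Z}c_n\rho^{-|n|}z^n,\qquad|s|\ge\eps\beta,\quad\zeta\in\T,\quad\|c\|_2\le10d,
\end{equation}
which are holomorphic for $1/\rho<|z|<\rho$. There is an integer $\ell$ such that each of them has at most $\ell$ zeros on $\T$. Indeed, for those which have a zero on $\T$ the number $s$ is bounded, so they form a normal family. No limit function vanishes identically, because $|\psi(\zeta)|\ge\eps\beta$, and Hurwitz's theorem applies.

We now make three successive enlargements $F\subset F_1\subset F_2\subset F_3$. The canonical projection onto $F_k$ is denoted by $P_k$.

\smallskip
\emph{Step 1: forcing many eigenvalues.} For $i\in A$ and $0\le j\le\ell$, add a one-dimensional block with unit vector $r_{i,j}$, on which the operator acts as $\lambda_i$. This gives a stage $(F_1,T_1,\mu)$. Put $C_1=10d(\ell+1)$ and fix $W>C_1/\beta$. The vectors
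\[u_b\ \ (b\in B),\qquad u_i-W\sum_jr_{i,j}\ \ (i\in A),\qquad r_{i,j}\]
form a basis of eigenvectors of $T_1$. In this basis, the coordinate of the vector $\sum v_iu_i+\sum t_{i,j}r_{i,j}$ on $r_{i,j}$ is $Wv_i+t_{i,j}$.

Let $(F_2,T_2,\mu_2)$ be a refinement along this basis, with parameter $\eta/4$. Denote by $(e_\lambda)_{\lambda\in\Sigma}$ those eigenvectors of $T_2$ which lie above one of the $r_{i,j}$, indexed by their eigenvalues. Each $u_b$ is still one of the basic eigenvectors of $T_2$, with an eigenvalue $\zeta_b\notin\Sigma$.

\smallskip
\emph{Step 2: eigenvectors with the same eigenvalues above $M$.} Let $D$ be the weighted shift on $\ell^2(\Z)$ defined by $(Da)_n=\rho^{|n+1|-|n|}a_{n+1}$. We have $\|D^{\pm1}\|\le\rho$, and $Dk_\lambda=\lambda k_\lambda$ for $\lambda\in\T$, where $k_\lambda=(\rho^{-|n|}\lambda^n)_{n\in\Z}$. For each $b\in B$, add a block $H_b$ which is a copy of $\operatorname{span}\{k_\lambda:\lambda\in\Sigma\}$, and write $k_\lambda^b$ for the copy of $k_\lambda$. On the resulting space $F_3$, define $T_3=T_2$ on $F_2$ and
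\[T_3a=Da+\eps a_0u_b\qquad(a\in H_b).\]
A direct computation shows that
\[z_{b,\lambda}=\eps u_b+(\lambda-\zeta_b)k^b_\lambda\qquad(b\in B,\ \lambda\in\Sigma)\]
satisfies $T_3z_{b,\lambda}=\lambda z_{b,\lambda}$. These vectors complete the eigenbasis of $T_2$ into a basis of $F_3$. Thus $T_3$ has finite order, and $(F_3,T_3,\mu_2)$ is an $(\eta/4)$-extension of $(F_2,T_2,\mu_2)$. For $v\in F_3$, let $v_\lambda$ and $v_{b,\lambda}$ be its coordinates on $e_\lambda$ and $z_{b,\lambda}$ in this basis.

\smallskip
\emph{Step 3: a change of basis.} For $v\in F_3$, write $P_1v=\sum v_iu_i+\sum t_{i,j}r_{i,j}$. Let $\KK$ be the compact set of pairs $(v,w)\in F_3\times F_3^*$ such that
\begin{gather*}
\max_{i\in A}|v_i|\ge\beta,\qquad\max_{b\in B}|w(u_b)|\ge\beta,\\
\max_{i,j}|t_{i,j}|\le C_1,\qquad\max_{b\in B}\|w|_{H_b}\|\le10d,\qquad\max(\|v\|,\|w\|)\le C_2.
\end{gather*}
We choose $C_2$ large in terms of the number of blocks of $F_3$. By \eqref{eq:blocks} and Chebyshev's inequality, each of the last three conditions then fails for $(P_3x(\omega),y_\omega|_{F_3})$ with probability at most $1/100$. So, for $x$ and $y$ as in the statement, this pair belongs to $\KK$ with probability at least $2/5$.

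Let $(v,w)\in\KK$, and pick $i\in A$ and $b\in B$ with $|v_i|\ge\beta$ and $|w(u_b)|\ge\beta$. For each $j$, the number $Wv_i+t_{i,j}$ is non-zero. By Lemma~\ref{ref}(i), and because $P_2z_{b',\lambda}=\eps u_{b'}$ for all $b'\in B$, this number is the sum of the $v_\lambda$ over the $e_\lambda$ lying above $r_{i,j}$. Hence $v_\lambda\ne0$ for at least $\ell+1$ values of $\lambda\in\Sigma$. On the other hand, $\lambda\mapsto w(z_{b,\lambda})$ is the restriction to $\Sigma$ of a function of the form \eqref{eq:psi}, so it vanishes at most $\ell$ times. By compactness,
\[\inf_{(v,w)\in\KK}\ \max_{b,\lambda}|v_\lambda\,w(z_{b,\lambda})|>0.\]

For each $\lambda\in\Sigma$, replace $e_\lambda$ by $e_\lambda-W'\sum_bz_{b,\lambda}$. We get another basis of eigenvectors of $T_3$, in which the coordinate of $v$ on $z_{b,\lambda}$ is $v_{b,\lambda}+W'v_\lambda$. The products $v_{b,\lambda}w(z_{b,\lambda})$ are bounded on $\KK$. So, if $W'$ is large, each $(v,w)\in\KK$ satisfies $|w(\Pi v)|\ge10$ for one of the rank-one coordinate projections $\Pi$ of the new basis. Let $\GG_0$ consist of $0$ and of these projections multiplied by $\pm1$ and $\pm\mathrm{i}$. For each $(v,w)\in\KK$, there is $G\in\GG_0$ with $\operatorname{Re}w(Gv)\ge5$.

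\smallskip
\emph{Conclusion.} Let $(F',T',\mu')$ be a refinement along the new basis, with parameter $\eta/4$. It is an $\eta$-extension of $(F,T,\mu)$. For $G\in\GG_0$, choose an admissible polynomial $f_G$ with $f_G(T')=G\oplus G^\sharp$, and let $\GG$ be the set of these polynomials.

Given $x$ and $y$, select $G_\omega\in\GG_0$ measurably, so that $\operatorname{Re}y_\omega(G_\omega P_3x(\omega))\ge5$ when $(P_3x(\omega),y_\omega|_{F_3})\in\KK$, and $G_\omega=0$ otherwise. Put $\gamma(\omega)=f_{G_\omega}$. On the blocks added by the last refinement, $\gamma(T')$ is a blockwise contraction. Therefore
\[\operatorname{Re}y(\gamma(T')x)\ge5\cdot\tfrac25-\|y\|\,\|x-P_3x\|\ge1.\qedhere\]
\end{proof}

We turn to conversion. The key is a linear form which equals $1$ on most unit vectors of $\ell^p(\Z_N)$, where $\Z_N=\Z/N\Z$, and which nevertheless almost vanishes on some translate of any given vector. We use Weil's estimate \cite[Theorem~5.41]{LN} in the following form. If $\chi$ is a multiplicative character of order $r>1$ modulo a prime $N$, and if $f$ is a monic polynomial over $\Z_N$ which has $m$ distinct roots in its splitting field and is not an $r$-th power, then $|\sum_{c\in\Z_N}\chi(f(c))|\le(m-1)\sqrt N$.

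\begin{lemma}\label{weil}
Let $0<\kappa<1$. There are arbitrarily large primes $N$ and functions $\xi:\Z_N\to\C$ such that:
\begin{enumerate}[(i)]
\item $\xi(g)=1$ for at least $(1-\kappa)N$ values of $g$;
\item $\xi(0)=\sqrt N$, and the restriction of $\xi$ to $\Z_N\setminus\{0\}$ has $\ell^{p'}$-norm at most $\sqrt N$;
\item for every Hilbert space $K$ and every $a\in\ell^p(\Z_N;K)$, there is $c\in\Z_N$ with
\[\Big\|\sum_g\xi(g+c)a(g)\Big\|\le\kappa\|a\|_p.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an integer $r\ge3/\kappa$. Define $\Phi$ on the $r$-th roots of unity by $\Phi(1)=0$, $\Phi(\ee(1/r))=2-r$, and $\Phi=1$ elsewhere. This function has mean zero, and the mean of $|\Phi|$ is at most $2$. So $\Phi(z)=\sum_{k=1}^{r-1}b_kz^k$ with $|b_k|\le2$. Since $p<2$, we can choose integers $m_1<m_2$ such that
\[4r^2m_1^{1-2/p}\le\frac{\kappa^2}{2}\qquad\text{and}\qquad16r^2m_2^{1-2/p}<\frac{\kappa^2r^{-m_1}}{4}.\]
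Let $N\equiv1\pmod r$ be a large prime and $\chi$ a character of order $r$ modulo $N$. Put $\xi(0)=\sqrt N$ and $\xi(g)=\Phi(\chi(g))$ for $g\ne0$. There are $1+2(N-1)/r\le\kappa N$ points at which $\xi\neq1$, which gives (i). The norm in (ii) is at most $rN^{1/p'}$, and $p'>2$, so (ii) holds for large $N$.

Gauss sums have modulus at most $\sqrt N$. Hence $|\sum_g\xi(g)\ee(gj/N)|\le2r\sqrt N$ for all $j$, and Plancherel's formula gives
\begin{equation}\label{eq:planch}
\frac1N\sum_c\Big\|\sum_g\xi(g+c)a(g)\Big\|^2\le4r^2\sum_g\|a(g)\|^2.
\end{equation}

Next, let $g_1,\dots,g_{m_2}$ be distinct and let $\zeta_1,\dots,\zeta_{m_2}$ be $r$-th roots of unity. Expand the condition $\chi(g_k+c)=\zeta_k$ as $\frac1r\sum_{j=0}^{r-1}(\bar\zeta_k\chi(g_k+c))^j$, and apply Weil's estimate to each non-constant term of the product over $k$. If $N$ is large enough in terms of $r$ and $m_2$, we obtain
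\begin{equation}\label{eq:pattern}
\#\{c:\chi(g_k+c)=\zeta_k\text{ for all }k\le m_2\}\ge\frac{N-m_2}{r^{m_2}}-m_2(\sqrt N+1)\ge\frac{N}{2r^{m_2}}.
\end{equation}

Now let $\|a\|_p=1$, and enumerate $\Z_N$ so that $\|a(g_1)\|\ge\|a(g_2)\|\ge\cdots$. Then $\|a(g_m)\|\le m^{-1/p}$, and so $\sum_{k>m}\|a(g_k)\|^2\le m^{1-2/p}$. Let $Z_1,\dots,Z_{m_2}$ be independent and uniformly distributed $r$-th roots of unity. By Chebyshev's inequality and the choice of $m_1$,
\[\Big\|\sum_{m_1<k\le m_2}\Phi(Z_k)a(g_k)\Big\|\le\frac\kappa2\]
with probability at least $1/2$. Independently of this event, the first $m_1$ variables all equal $1$ with probability $r^{-m_1}$, and $\Phi$ then vanishes on them. By \eqref{eq:pattern}, it follows that
\[\Big\|\sum_{k\le m_2}\xi(g_k+c)a(g_k)\Big\|\le\frac\kappa2\]
for a proportion at least $r^{-m_1}/4$ of the $c\in\Z_N$. By \eqref{eq:planch} and the choice of $m_2$, the sum over $k>m_2$ has norm greater than $\kappa/2$ for a proportion of the $c$ which is smaller than $r^{-m_1}/4$. Some $c$ therefore satisfies (iii).
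\end{proof}

\begin{proposition}[Conversion]\label{conv}
Let $(F,T,\mu)$ be a stage, $q$ a polynomial and $0<\eta<1$. There is an $\eta$-extension $(F',T',\mu')$ such that, for every Hilbert space $K$ and every $x\in F'(K)$, some integer $c\ge0$ satisfies
\[\|T'^cx-q(T)Px\|\le\big(5+4\max_\T|q|\big)\|x-Px\|+\eta\|x\|.\]
\end{proposition}

\begin{proof}
Put $C=2+4\max_\T|q|$ and $\eps=\eta/4$. Again $P_k$ denotes the canonical projection onto the intermediate space $F_k$. All the blocks added below are one-dimensional and placed in $\Lambda$, so their sum carries an $\ell^p$-norm.

\smallskip
\emph{Step 1: imitating $q(T)$ by commuting projections.} Let $(u_i)$ be a normalized basis with $Tu_i=\lambda_iu_i$, and put $q_i=q(\lambda_i)$. Fix $\delta>0$ and an integer $J$. For each $i$ and each non-empty $A\subseteq\{1,\dots,J\}$, add a block with unit vector $r_{i,A}$, on which the operator acts as $\lambda_i$. This gives a stage $(F_1,T_1,\mu)$. Write $x\in F_1(K)$ as
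\[x=\sum_iu_i\otimes x_{i,\emptyset}+\delta\sum_{i,\,A\ne\emptyset}r_{i,A}\otimes x_{i,A}.\]
For $b\le J$, define $\Pi_b$ by the following formulas, where $b\notin A$:
\[(\Pi_bx)_{i,A}=q_i\big(x_{i,A}+x_{i,A\cup\{b\}}\big),\qquad(\Pi_bx)_{i,A\cup\{b\}}=(1-q_i)\big(x_{i,A}+x_{i,A\cup\{b\}}\big).\]
For each $i$, this is the idempotent matrix $\left(\begin{smallmatrix}q_i&q_i\\1-q_i&1-q_i\end{smallmatrix}\right)$ acting on the $b$-th factor of $(\C^2)^{\otimes J}$. Hence the $\Pi_b$ are projections which commute with each other and with $T_1$. The matrix has norm at most $C$ on $K\oplus_pK$, so
\[\|(I-P)\Pi_bx\|\le C\delta\Big(\sum_{i,A}\|x_{i,A}\|^p\Big)^{1/p}\le C\|x-Px\|+C\delta\sum_i\|x_{i,\emptyset}\|.\]
We fix $\delta$ so that the last term is at most $\eps\|x\|$ for all $K$ and $x$. Furthermore,
\[P\Pi_bx-q(T)Px=\sum_iq_iu_i\otimes x_{i,\{b\}}.\]
Since $\delta^p\sum_b\sum_i\|x_{i,\{b\}}\|^p\le\|x\|^p$, there is $b$ with $\max_i\|x_{i,\{b\}}\|\le\delta^{-1}J^{-1/p}\|x\|$. So, if $J$ is large, for each $x\in F_1(K)$ there is $b$ such that
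\begin{equation}\label{eq:step1}
\|\Pi_bx-q(T)Px\|\le C\|x-Px\|+2\eps\|x\|.
\end{equation}

\smallskip
\emph{Step 2: imitating the projections by powers.} Let $(v_l)_{1\le l\le d}$ be a normalized basis of $F_1$ diagonalizing $T_1$ and all the $\Pi_b$. Each $\Pi_b$ is a coordinate projection in this basis. Let $C_1$ be such that $\sum\|x_l\|\le C_1\|\sum v_l\otimes x_l\|$ for all $K$. Choose $\delta'>0$ such that $\delta'C_1\le\eps$, and $\delta'\sum|X_l|\le\eps$ for every $X=\sum X_lv_l$ in the support of $\mu$. Then choose $\kappa>0$ with $\kappa d\,(1+C_1+2/\delta')\le\eps$.

Lemma~\ref{weil} provides distinct primes $N_1,\dots,N_d$ and functions $\xi_l$ on $\Z_{N_l}$. Put $h_l(a)=\sum_g\xi_l(g)a(g)$. We obtain $F_2$ by adding a block with unit vector $r'_{l,g}$ for each $l$ and each $g\in\Z_{N_l}\setminus\{0\}$. Since $\xi_l(0)\ne0$, every $x\in F_2(K)$ can be written in a unique way as
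\begin{equation}\label{eq:coord}
x=\sum_lv_l\otimes h_l(a_l)+\delta'\sum_{l,\,g\ne0}r'_{l,g}\otimes a_l(g),\qquad a_l\in\ell^p(\Z_{N_l};K).
\end{equation}
Let $a_l'$ be the restriction of $a_l$ to the non-zero residues. By Lemma~\ref{weil}(ii) and H\"older's inequality, $\|a_l(0)\|\le\|h_l(a_l)\|+\|a_l'\|_p$. Thus $\|a_l\|_p\le\|h_l(a_l)\|+2\|a'_l\|_p$, and
\begin{equation}\label{eq:norma}
\delta'\Big(\sum_l\|a_l\|_p^p\Big)^{1/p}\le\delta'C_1\|x\|+2\|x-P_1x\|.
\end{equation}

In the coordinates \eqref{eq:coord}, let $T_2$ multiply each $a_l$ by the eigenvalue of $T_1$ at $v_l$, and let $U$ replace each $a_l$ by $a_l(\cdot-1)$. These operators commute and have finite order, and $T_2$ is the direct sum of $T_1$ and of unimodular scalars.

Let $X=\sum X_lv_l$ have law $\mu$, and let $g_l$ be uniform on $\Z_{N_l}$, all these variables being independent. Let $\mu_2$ be the law of the vector of $F_2$ with coordinates $a_l=X_l\one_{\{g_l\}}$. This measure is invariant under $T_2$ and under $U$. With probability at least $1-d\kappa\ge1-\eps$, we have $\xi_l(g_l)=1$ for all $l$, and the vector is then within $\delta'\sum|X_l|\le\eps$ of $X$. So $(F_2,T_2,\mu_2)$ is an $\eps$-extension of $(F_1,T_1,\mu)$.

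Let $x\in F_2(K)$ and $b\le J$. By the Chinese remainder theorem, there is an integer $c\ge0$ with the following residues. If $\Pi_bv_l=v_l$, then $c\equiv0\pmod{N_l}$. If $\Pi_bv_l=0$, then $c$ is congruent modulo $N_l$ to the element given by Lemma~\ref{weil}(iii) for $a_l$. By \eqref{eq:norma},
\[\|P_1U^cx-\Pi_bP_1x\|\le\kappa\sum_l\|a_l\|_p\le\kappa d\,(C_1+2/\delta')\|x\|\le\eps\|x\|.\]
Translations preserve $\|a_l\|_p$, so \eqref{eq:norma} also bounds $\|(I-P_1)U^cx\|$. Altogether,
\begin{equation}\label{eq:step2}
\|U^cx-\Pi_bP_1x\|\le2\|x-P_1x\|+2\eps\|x\|.
\end{equation}

\smallskip
\emph{Conclusion.} Apply Lemma~\ref{ref}, with parameter $\eps$, to $(F_2,T_2,\mu_2)$, to $U$, and to a basis diagonalizing $T_2$ and $U$. We get an $\eta$-extension $(F',T',\mu')$ of $(F,T,\mu)$ in which $U'=U\oplus U^\sharp$ is a power of $T'$, with $\|U^\sharp\|\le1$. Given $x\in F'(K)$, choose $b$ as in \eqref{eq:step1} for $P_1x$, and then $c$ as in \eqref{eq:step2} for $P_2x$. We obtain
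\begin{align*}
\|U'^cx-q(T)Px\|&\le\|x-P_2x\|+2\|P_2x-P_1x\|+C\|P_1x-Px\|+4\eps\|x\|\\
&\le(C+3)\|x-Px\|+\eta\|x\|.\qedhere
\end{align*}
\end{proof}

\section{An ergodic operator whose non-zero vectors are all hypercyclic}\label{s3}

We construct stages $(F_n,T_n,\mu_n)$, together with an increasing sequence of finite sets $\LL_n$ of admissible functions. The space $F_0$ is a single one-dimensional block, $T_0=I$, the measure $\mu_0$ is the Dirac mass at a unit vector, and $\LL_0=\{z^{-1},1,z\}$. Fix a sequence $(q_n)_{n\equiv2\,(\mathrm{mod}\,4)}$ in which every polynomial with coefficients in $\mathbb Q+\mathrm i\mathbb Q$ occurs infinitely often. Step $n$, which leads from stage $n$ to stage $n+1$, depends on $n$ modulo $4$ and on a parameter $\eta_n>0$.
\begin{itemize}
\item If $n\equiv0$, it is an $\eta_n$-splitting. We put in $\LL_{n+1}$ all the polynomials $[f_-,f_+]$ with $f_\pm\in\LL_n$.
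\item If $n\equiv1$, it is the $\eta_n$-extension of Proposition~\ref{sep}, for $\alpha=1/n$ and for the subspace $M$ of \eqref{eq:M} given by the preceding splitting. We put the set $\GG$ in $\LL_{n+1}$.
\item If $n\equiv2$, it is the $\eta_n$-extension of Proposition~\ref{conv} for $q_n$.
\item If $n\equiv3$, we add a one-dimensional block at the least unused index of $\N$. The operator acts as the identity on it, and the measure is unchanged.
\end{itemize}
In all cases, $\LL_{n+1}$ also contains $\LL_n$ and the monomials $z^c$ for which $|c|$ does not exceed the order of $T_{n+1}$. Let $R_n$ be the sum of the blocks added at step $n$, and $D_n$ the blockwise operator on it. Put
\[\Delta_n(f)=f(T_{n+1})-f(T_n)\oplus f(D_n),\]
where $T_n$ acts on the double of $F_n$ if $n\equiv0$. Using Lemma~\ref{stab}, we choose $\eta_n\le2^{-n-2}$ so small that
\begin{equation}\label{eq:choice}
\sum_{f\in\LL_n}\|\Delta_n(f)\|_*\le2^{-n}\qquad\text{and}\qquad\max_{f\in\LL_n}\|f(D_n)\|\le2.
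\end{equation}

Let $\Omega_n$ be the product of copies of $\{-1,1\}$ indexed by the splitting steps $m\ge n$, with the product probability. Thus $\Omega_n=\{-1,1\}\times\Omega_{n+1}$ if $n\equiv0$, and $\Omega_n=\Omega_{n+1}$ otherwise. Put $X_n=F_n(L^2(\Omega_n))$. In all cases,
\[X_{n+1}=X_n\oplus R_n(L^2(\Omega_{n+1})).\]
Every index of $\N$ is eventually used, and every block of $X_n$ is a separable infinite-dimensional Hilbert space. So the completion $X$ of $\bigcup X_n$ is isometric to $E(\ell^2)$.

Let $Q_n$ be the canonical projection of $X$ onto $X_n$. We identify $F_n$ with the constant functions in $X_n$, and let $\pi_n:X\to F_n$ be the blockwise orthogonal projection. Functions of finitely many signs are dense in $L^2(\Omega_n)$, so $\bigcup F_n$ is dense in $X$. Hence $Q_n$ and $\pi_n$ tend strongly to the identity.

Consider the invertible operators $S_n=T_n\oplus\bigoplus_{m\ge n}D_m$ on $X$. We have $f(S_{n+1})-f(S_n)=\Delta_n(f)\oplus0$. By \eqref{eq:choice}, both $(S_n)$ and $(S_n^{-1})$ converge in norm, so
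\[T=\lim_{n\to\infty}S_n\]
is an invertible operator on $X$. For $f\in\LL_n$, we have $\|f(T)-f(S_n)\|\le2^{1-n}$, and therefore
\begin{equation}\label{eq:limit}
\|f(T)x-f(T_n)Q_nx\|\le2\|x-Q_nx\|+2^{1-n}\|x\|\qquad(x\in X).
\end{equation}

Thanks to the splittings, a similar estimate holds when the polynomial depends on $\omega$.

\begin{lemma}\label{fibre}
Let $\gamma:\Omega_n\to\LL_n$ take its values among polynomials and depend on finitely many signs. There is a polynomial $f$ such that
\[\|f(T)x-\gamma(T_n)Q_nx\|\le4\|x-Q_nx\|+2^{1-n}\|x\|\qquad(x\in X).\]
\end{lemma}

\begin{proof}
Define $\gamma_m:\Omega_m\to\LL_m$ for $m\ge n$ as follows. We start with $\gamma_n=\gamma$. If $m\equiv0$, then $\gamma_{m+1}(\omega)=[\gamma_m(-1,\omega),\gamma_m(1,\omega)]$. Otherwise, $\gamma_{m+1}=\gamma_m$. We claim that
\[\|\gamma_{m+1}(T_{m+1})-\gamma_m(T_m)\oplus B_m\|\le2^{-m}\]
for some blockwise operator $B_m$ with $\|B_m\|\le2$. If $m\equiv0$, the difference can be made zero, by \eqref{eq:bracket}. Otherwise, take $B_m=\gamma_m(D_m)$. Its norm is at most $2$, because the sets $\{\gamma_m=f\}$ decompose each block orthogonally. The difference is then $\sum_f\Delta_m(f)\otimes\one_{\{\gamma_m=f\}}$, and \eqref{eq:choice} applies.

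For some $N\ge n$, the map $\gamma_N$ is constant, equal to a polynomial $f\in\LL_N$. Summing the above estimates, we get
\[\|f(T_N)Q_Nx-\gamma(T_n)Q_nx\|\le2\|Q_Nx-Q_nx\|+\sum_{m=n}^{N-1}2^{-m}\|x\|.\]
We conclude with \eqref{eq:limit} at stage $N$.
\end{proof}

\begin{proposition}\label{cyclic}
Every non-zero vector of $X$ is cyclic for $T$.
\end{proposition}

\begin{proof}
Let $x\in X$ and $y\in X^*$ have norm $1$. It suffices to find a polynomial $f$ with $y(f(T)x)\ne0$. Choose $n_0$, and elements $\varphi\in F_{n_0}^*$ and $z\in F_{n_0}$ of norm $1$, such that $\varphi(\pi_{n_0}x)\ne0$ and $y(z)\ne0$. Let $\alpha>0$ be such that these two numbers have modulus greater than $2\alpha$.

For $n\ge n_0$, let $x^n(\omega)\in F_n$ and $y^n_\omega\in F_n^*$ be the functions on $\Omega_n$ which represent $Q_nx$ and $y|_{X_n}$. Put
\[a_n(\omega)=\varphi(\pi_{n_0}x^n(\omega)),\qquad b_n(\omega)=y^n_\omega(z).\]
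The functions $a_n$ and $b_n$ are obtained from $a_{n_0},b_{n_0}\in L^2(\Omega_{n_0})$ by integrating out the signs of the steps preceding $n$. They therefore converge in $L^2$ to the constants $\varphi(\pi_{n_0}x)$ and $y(z)$. Let $n\equiv0\pmod4$ be so large that $1/(n+1)\le\alpha$ and that each of the events $\{|a_n|<2\alpha\}$ and $\{|b_n|<2\alpha\}$ has probability at most $1/10$. Then, for $\omega$ in a subset of $\Omega_{n+1}$ of probability at least $3/5$,
\[|a_n(-1,\omega)|\ge2\alpha\qquad\text{and}\qquad|b_n(1,\omega)|\ge2\alpha.\]

Fix such an $\omega$. Let $M\subset F_{n+1}$ be the subspace of \eqref{eq:M}, and $P$ the projection of $F_{n+1}$ onto the double of $F_n$. The functional $v\mapsto\varphi\big(\pi_{n_0}((Pv)(-1))\big)$ on $F_{n+1}$ has norm at most $\sqrt2$. It vanishes on $M$ and takes the value $a_n(-1,\omega)$ at $x^{n+1}(\omega)$. Hence $\dist(x^{n+1}(\omega),M)\ge\alpha$. Moreover, $z\otimes\one_+$ belongs to $M$, has norm at most $1$, and satisfies $y^{n+1}_\omega(z\otimes\one_+)=b_n(1,\omega)/2$. Hence $\|y^{n+1}_\omega|_M\|\ge\alpha$.

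Proposition~\ref{sep}, which was used at step $n+1$, thus applies to $Q_{n+2}x$ and $y|_{X_{n+2}}$. It yields a measurable map $\gamma:\Omega_{n+2}\to\GG\subseteq\LL_{n+2}$ with $|y(\gamma(T_{n+2})Q_{n+2}x)|\ge1$. After changing $\gamma$ on a set of small probability, we may assume that it depends on finitely many signs and that this quantity is at least $1/2$. Lemma~\ref{fibre} then gives a polynomial $f$ with
\[|y(f(T)x)|\ge\tfrac12-4\|x-Q_{n+2}x\|-2^{-n-1},\]
and the right-hand side is positive for large $n$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
The operator $T$ on $E(\ell^2)$ is invertible and ergodic, and every non-zero vector is hypercyclic for $T$ and for $T^{-1}$.
\end{theorem}

\begin{proof}
Let $x\ne0$, and let $q$ be a polynomial with coefficients in $\mathbb Q+\mathrm i\mathbb Q$. Consider the infinitely many $n\equiv2$ with $q_n=q$, and let $N_n$ be the order of $T_{n+1}$. Proposition~\ref{conv}, applied with $K=L^2(\Omega_n)$ to $Q_{n+1}x$, gives $0\le c_n<N_n$ such that
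\[\|T_{n+1}^{c_n}Q_{n+1}x-q(T_n)Q_nx\|\le\big(5+4\max_\T|q|\big)\|x-Q_nx\|+\eta_n\|x\|.\]
The right-hand side tends to $0$, and $q(T_n)Q_nx=q(S_n)Q_nx$ tends to $q(T)x$. The monomials $z^{c_n}$ and $z^{c_n-N_n}$ belong to $\LL_{n+1}$ and take the same value at $T_{n+1}$. By \eqref{eq:limit}, both $T^{c_n}x$ and $T^{c_n-N_n}x$ tend to $q(T)x$. The vectors $q(T)x$ are dense by Proposition~\ref{cyclic}, so $x$ is hypercyclic for $T$ and for $T^{-1}$.

We have $d(\mu_n,\mu_{n+1})\le2^{-n-2}$, and the Prokhorov distance is complete. So $(\mu_n)$ converges weakly to a Borel probability measure $\mu$ on $X$, with $d(\mu,\mu_0)\le1/2$. As $d(\delta_0,\mu_0)=1$, we have $\mu\ne\delta_0$. Each $\mu_n$ is $S_n$-invariant, the sequence $(\mu_n)$ is tight, and $\|T-S_n\|\to0$. Hence, for every bounded Lipschitz function $g$,
\[\int(g\circ T-g)\,d\mu=\lim_{n\to\infty}\int(g\circ T-g\circ S_n)\,d\mu_n=0,\]
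which means that $\mu$ is $T$-invariant. By the ergodic decomposition theorem, $T$ has an ergodic invariant probability measure $\nu\neq\delta_0$. Its support is closed, $T$-invariant and contains a non-zero vector. It is therefore the whole space.
\end{proof}

The next corollary contains the theorem stated in the introduction and answers Question~\ref{Q1}.

\begin{corollary}
Let $1<p<2$, and let $X$ be the real or complex space $L^p[0,1]$. There is an invertible ergodic operator $T$ on $X$ such that every non-zero vector is hypercyclic for $T$ and for $T^{-1}$. If $\nu$ is an ergodic measure with full support for $T$, then
\[\overline{Bd}(N(x,V))\ge\nu(V)>0\]
for every $x\ne0$ and every non-empty open set $V$. In particular,
\[RHC(T)=\bigcup_{a\in\SS}UFHC_a(T)=X\setminus\{0\}.\]
\end{corollary}

\begin{proof}
Let $(h_j)$ be the Haar system, normalized in $L^p$, and let $E$ be the completion of the finitely supported sequences for the norm
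\[\|a\|=\Big\|\Big(\sum_j|a_j|^2|h_j|^2\Big)^{1/2}\Big\|_{L^p}.\]
Its unit vectors form a normalized $1$-unconditional basis, and any infinite family of disjointly supported Haar functions provides a set $\Lambda$. By Paley's inequality for Hilbert-valued functions, $E(\ell^2)$ is isomorphic to $L^p([0,1];\ell^2)$, which is isomorphic to $L^p[0,1]$ (see \cite[Sections~2.c and~2.d]{LT}). So Theorem~\ref{main} applies to the complex space $L^p[0,1]$. As a real space, the latter is the square of real $L^p[0,1]$, and is thus isomorphic to it. This gives the real case.

By Birkhoff's theorem, there is $x_0$ such that $A=N(x_0,V)$ has density $\nu(V)$. For each $L$, the set of all $u$ such that $T^nu\in V$ for every $n\in A\cap[1,L]$ is open and non-empty. The orbit of any $x\ne0$ visits this set infinitely often, and so $\overline{Bd}(N(x,V))\ge\nu(V)$. The last assertion follows from \eqref{eq:EEM}.
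\end{proof}

\begin{remark}
The construction can be carried out on spaces which are much closer to a Hilbert space. Fix exponents $1<p_n<2$ increasing to $2$, omit the steps $n\equiv3$, and define $E$ along the induction: the blocks added at step $n$ form an $\ell^{p_n}$-sum, which is joined to the previous ones by an $\ell^2$-sum. The proofs are unchanged, since they only use unconditionality and the exact norm on the blocks added by a single conversion step. The space obtained has the form $\big(\bigoplus_n\ell^{p_n}_{k_n}(\ell^2)\big)_{\ell^2}$. It has cotype $2$. It also has type $r$ for every $r<2$, because the sum of its first $n$ summands is isomorphic to a Hilbert space for each $n$.
\end{remark}

The exponent $2$ itself cannot be reached in this way. Suppose that $\xi$ satisfies condition (i) of Lemma~\ref{weil}. By Plancherel's formula, there is an additive character $a$ of $\Z_N$, normalized in $\ell^2$, such that $|\sum_g\xi(g+c)a(g)|\ge\sqrt{1-\kappa}$ for every $c$. So this lemma is false for $p=2$, and we are left with the following problem.

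\begin{question}
Does every frequently hypercyclic operator on a Hilbert space, or more generally on a space of type $2$, have a non-trivial closed invariant subset?
\end{question}

\begin{thebibliography}{99}

\bibitem{BCNR} C. Badea, F. Calderaro, W. Noor and L. V. Reis, \emph{A Hilbert space counterexample to the invariant subset problem}, arXiv:2612.17942.

\bibitem{BG} F. Bayart and S. Grivaux, \emph{Frequently hypercyclic operators}, Trans. Amer. Math. Soc. 358 (2006), 5083--5117.

\bibitem{BMPP} J. B\`es, Q. Menet, A. Peris and Y. Puig, \emph{Recurrence properties of hypercyclic operators}, Math. Ann. 366 (2016), 545--572.

\bibitem{CB} Claude (Anthropic), preprint on the coupled-block counterexample to the invariant subspace problem, Hexagon 2612.00240v1.

\bibitem{EEM} R. Ernst, C. Esser and Q. Menet, \emph{$\mathcal U$-frequent hypercyclicity notions and related weighted densities}, Israel J. Math. 241 (2021), 817--848.

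\bibitem{GLM} S. Grivaux and A. L\'opez-Mart\'inez, \emph{Recurrence properties for linear dynamical systems: an approach via invariant measures}, J. Math. Pures Appl. 169 (2023), 155--188.

\bibitem{GM} S. Grivaux and \'E. Matheron, \emph{Invariant measures for frequently hypercyclic operators}, Adv. Math. 265 (2014), 371--427.

\bibitem{GR} S. Grivaux and M. Roginskaya, \emph{A general approach to Read's type constructions of operators without non-trivial invariant closed subspaces}, Proc. Lond. Math. Soc. 109 (2014), 596--652.

\bibitem{LN} R. Lidl and H. Niederreiter, \emph{Finite Fields}, 2nd edition, Cambridge University Press, 1997.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach Spaces II}, Springer, 1979.

\bibitem{Read} C. J. Read, \emph{The invariant subspace problem for a class of Banach spaces, 2: hypercyclic operators}, Israel J. Math. 63 (1988), 1--40.

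\bibitem{Sh} S. Shkarin, \emph{On the spectrum of frequently hypercyclic operators}, Proc. Amer. Math. Soc. 137 (2009), 123--134.

\bibitem{Wal} D. Walmsley, \emph{An invertible Hilbert space counterexample to the invariant subset problem which is not weakly mixing}, arXiv:2612.37573.

\bibitem{Mot} \emph{A motivated explanation of the negative solution to the invariant subspace problem}, arXiv:2612.21477.

\bibitem{Lp} \emph{Quasinilpotent counterexamples to the invariant subspace problem on reflexive $L^p$ spaces}, arXiv:2612.12033.

\end{thebibliography}

\end{document}
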